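\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{definition}{Definition}
\newenvironment{enumerate1}{\begin{enumerate}[\upshape (1)]}{\end{enumerate}}
\newenvironment{enumeratea}{\begin{enumerate}[\upshape (a)]}{\end{enumerate}}
\newcommand{\step}[1]{\smallskip\textit{#1.}\;}

\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cV{\mathcal{V}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
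\newcommand\NN{\mathbb{N}}
\newcommand\gm{\mathbb{G}_{\mathrm m}}
\newcommand\mmu{\boldsymbol{\mu}}
\newcommand\K{\mathrm{K}}
\newcommand\CH{\operatorname{CH}}
\newcommand\spec{\operatorname{Spec}}
\newcommand\ord{\operatorname{ord}}
\newcommand\age{\operatorname{age}}
\newcommand\gr{\operatorname{gr}}
\newcommand\trdeg{\operatorname{trdeg}}
\newcommand\hC{\widehat{C}}

\title{The K-theory of quotient stacks\\under flips and the minimal model program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bondal, Orlov and Kawamata conjectured that a flip $\cX\dashrightarrow\cY$ of smooth projective varieties, or of orbifolds, embeds the derived category of $\cY$ in that of $\cX$. We prove the K-theoretic form of this conjecture in characteristic zero, in every dimension and with no hypothesis on the shape of the flip: algebraic correspondences split the rational higher K-theory of $\cY$ off that of $\cX$. For varieties the Chow groups split integrally. We also treat a whole run of the minimal model program with scaling, with arbitrarily singular intermediate steps. In particular, the Chow motive of a canonically polarized manifold is a summand of a sum of Tate twists of the motive of any smooth projective birational model.
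\end{abstract}

\section*{Introduction}

In \cite{VV}, G.~Vezzosi and A.~Vistoli expressed the rational K-theory of a smooth quotient stack $\cX=[P/G]$ with finite stabilizers through the \emph{geometric parts} of the K-theory of the fixed loci of the dual cyclic subgroups $\sigma\simeq\mmu_r$ of $G$:
\[
\K_*(P,G)\simeq\prod_{\sigma}\bigl(\K_*(P^\sigma,C_G(\sigma))_{\rm geom}\otimes\QQ(\zeta_{|\sigma|})\bigr)^{w_G(\sigma)}.
\]
Here $\sigma$ runs over conjugacy classes, and $w_G(\sigma)=N_G(\sigma)/C_G(\sigma)$. F.~Sala, L.~Schadeck and A.~Vistoli \cite{SSV} showed that the geometric part is intrinsic, and that for a tame stack it is the K-theory of coherent sheaves on the moduli space $X$. So the K-theory of $X$ is a direct summand of that of $\cX$.

When $X$ is smooth, $\cX\to X$ is the simplest of the birational operations that lower the canonical class, and this splitting is the simplest case of a general expectation. A.~Bondal and D.~Orlov \cite{BO}, and Y.~Kawamata for orbifolds \cite{Ka}, predicted that a flip $\cX\dashrightarrow\cY$ gives a fully faithful functor $D^b(\cY)\to D^b(\cX)$. The K-theory of $\cY$ should then be split off by correspondences.

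To our knowledge, in arbitrary dimension even this consequence was available only for flips of a prescribed form. These include standard flips (\cite{BO}, and \cite{LLW,Ji} for Chow motives), toroidal flips (see \cite{Ka}), suitable variations of GIT quotients of smooth varieties \cite{BFK,HL}, and some homogeneous models \cite{LX}. Analogues in quantum cohomology are proved in \cite{Ir,GYY}. For a bare inequality of canonical divisors the prediction on derived categories is false \cite{ZZ}.

\medskip
We prove the splitting for all flips (Theorem~\ref{thm:flip}). The same statement covers divisorial contractions, changes of stack structure, and the special McKay correspondence in every dimension. We then allow a whole run of the minimal model program with scaling, in which only the two ends are required to be orbifolds (Theorem~\ref{thm:scaling}); there the splitting is given by Laurent series of correspondences. No conjecture on algebraic cycles is used. We do not construct a functor between derived categories, and we do not treat flops.

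The proof attaches to an affine open subset $U$ common to $\cX$ and $\cY$ a complex of algebraic cycles on the space of formal loops in $U$. One completion of this complex computes the Chow groups of the inertia of $\cX$, and another those of the inertia of $\cY$. The decrease of the canonical class makes the first completion map to the second.

Several ideas are borrowed. Comparing birational varieties through a Floer complex of a common affine open subset is the strategy of M.~McLean \cite{Mc}, who works in symplectic cohomology. Our differential imitates the deformation of symplectic cohomology by boundary divisors in \cite{BSV}; for other links between algebraic loops and Floer or quantum cohomology see \cite{AK,Bu}. We use the factorization spaces of A.~Beilinson and V.~Drinfeld \cite{BD}, the renormalized dimension of \cite{Dr}, the twisted arcs of T.~Yasuda \cite{Ya}, and the cycle complexes of M.~Rost \cite{Ro}.

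\subsection*{Conventions and notations}

The base field $k$ is algebraically closed of characteristic $0$. All K-groups, Chow groups and Milnor K-groups are tensored with $\QQ$. When $\cX$ and $\cY$ are varieties, everything that concerns cycles holds with integer coefficients, with the same proofs.

An \emph{orbifold} $\cX$ is a connected smooth separated Deligne--Mumford stack of finite type, with trivial generic stabilizer and projective moduli space $X$. Its dimension is denoted by $d$. It is a quotient $[P/\mathrm{GL}_d]$ by \cite[Theorem 2.18]{EHKV}. Divisors have rational coefficients, so that divisors on $\cX$ are the same as $\QQ$-Cartier divisors on $X$; ampleness refers to $X$. Canonical divisors of birational orbifolds are computed with the same rational $d$-form.

We write $I\cX=\coprod_r\operatorname{Hom}^{\rm rep}(\mathcal B\mmu_r,\cX)$ for the cyclotomic inertia. It is smooth, and finite over $\cX$. By \cite[Theorem 2.1]{KV} there is a finite flat cover $\nu\colon T\to I\cX$ with $T$ a smooth projective scheme; we take it of constant degree $e$. The class $\pi=e^{-1}[T\times_{I\cX}T]\in\CH_*(T\times T)$ is idempotent, and $\mathfrak h(I\cX)=(T,\pi)$ is the Chow motive of $I\cX$. If $\cX$ is a variety we take $T=X$.

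A \emph{correspondence} from $I\cX$ to $I\cY$ is a class $\alpha\in\CH_*(T_\cX\times T_\cY)$, \emph{not necessarily homogeneous}, with $\pi_\cY\circ\alpha\circ\pi_\cX=\alpha$. The identity of $I\cX$ is $\pi_\cX$.

For a scheme $V$ of finite type, $C(V)=\bigoplus_{x\in V}\K^M_*(k(x))$ is the complex of \cite{Ro}, with differential $\partial$ and homology $A(V)$. The part of $A(V)$ of Milnor degree zero is $\CH_*(V)$. The letter $S$ denotes a quasi-projective scheme of parameters.

\section{The splitting of the K-theory of an orbifold}

We first put the decomposition theorem in a form in which correspondences act on it.

\begin{proposition}\label{prop:K}
The group $\K_i(\cX)$ is isomorphic to the image of $\pi$ on the higher Chow groups $\bigoplus_j\CH_j(T,i)$.
\end{proposition}

\begin{proof}
Write $\cX=[P/G]$ with $G=\mathrm{GL}_d$, and let $\sigma\subseteq G$ be dual cyclic of order $r$. By the normal basis theorem, $\QQ(\zeta_r)$ is a free $\QQ[w_G(\sigma)]$-module of rank $n_\sigma=[(\ZZ/r)^*:w_G(\sigma)]$. So the $\sigma$-factor in the formula of \cite{VV} is a sum of $n_\sigma$ copies of the geometric K-theory of $[P^\sigma/C_G(\sigma)]$.

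Now $n_\sigma$ is also the number of conjugacy classes of embeddings $\mmu_r\to G$ with image conjugate to $\sigma$, and each class contributes one copy of $[P^\sigma/C_G(\sigma)]$ to $I\cX$. Hence $\K_i(\cX)$ is the geometric K-theory of $I\cX$. By \cite{SSV} this is $\K'_i(M)$, where $M$ is the moduli space of $I\cX$.

By Riemann--Roch \cite{Bl}, $\K_i'(M)\simeq\bigoplus_j\CH_j(M,i)$, and these are the higher Chow groups of the stack $I\cX$ by \cite[Theorem 3]{EG}. Finally $\nu_*\nu^*=e$ and $\nu^*\nu_*=e\pi$.
\end{proof}

\begin{theorem}\label{thm:flip}
Let $\cX$ and $\cY$ be orbifolds, and let $X\to Z\leftarrow Y$ be birational morphisms to a normal projective variety. Assume that $-K_\cX$ and $K_\cY$ are ample over $Z$, and that $K_\cX\geq K_\cY$ on a common resolution. Then there are correspondences $G$ from $I\cY$ to $I\cX$ and $F$ from $I\cX$ to $I\cY$ with
\[
F\circ G=\mathrm{id}_{I\cY}.
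\]
They exhibit $\K_i(\cY)$ as a direct summand of $\K_i(\cX)$ for every $i$. If $\cX$ and $\cY$ are varieties, $F$ and $G$ exist with integer coefficients.
\end{theorem}

By the negativity lemma \cite[Lemma 3.39]{KM}, it is enough to check $K_\cX\geq K_\cY$ over the points of codimension one of $Z$. So this hypothesis is automatic for a flip, and also whenever $\cY$ is a variety. Taking $Z=X$ we get a higher-dimensional, K-theoretic form of the special McKay correspondence of \cite{IU}.

\begin{corollary}
Let $Y\to X$ be a projective resolution of the moduli space of an orbifold $\cX$, with $K_Y$ relatively ample. Then $\K_*(Y)$ is split off $\K_*(\cX)$ by correspondences.
\end{corollary}

We turn to sequences of flips and contractions. A prime divisor of $\cX$ defines a valuation of the function field, the order of vanishing in an \'etale chart. Its value group is $m\ZZ$, where $m$ is the order of the generic stabilizer of the divisor. Call $\cV(\cX)$ the set of these valuations. If $\cY$ is birational to $\cX$ and $v\in\cV(\cX)\cap\cV(\cY)$, then the two stacks agree at the generic point of the divisor, both being the $m$-th root stack of the valuation ring.

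\begin{definition}
A birational map of orbifolds $f\colon\cX\dashrightarrow\cY$ is a \emph{scaling map} if there are ample divisors $H_\cX$, $H_\cY$ and a rational number $\tau>0$ such that
\begin{equation}\label{eq:scaling}
\begin{aligned}
v(H_\cX+\tau K_\cX)&\geq v(H_\cY)&&\text{for all }v\in\cV(\cX),\\
v(H_\cY-\tau K_\cY)&\geq v(H_\cX)&&\text{for all }v\in\cV(\cY),
\end{aligned}
\end{equation}
with equality, in each line, exactly when $v\in\cV(\cX)\cap\cV(\cY)$.
\end{definition}

When $\cV(\cY)\subseteq\cV(\cX)$ the second line follows from the first. The definition then says that $f$ is negative for $K_\cX+\tau^{-1}H_\cX$, and that the image of this divisor on $\cY$ is ample. For instance, run the $K_\cX$-minimal model program with scaling of $H_\cX$, and let $t>0$ be a rational number smaller than the thresholds of the steps performed. If the result is an orbifold $\cY$ on which the image of $K_\cX+tH_\cX$ is ample, then $\cX\dashrightarrow\cY$ is a scaling map, whatever the singularities met along the way.

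\begin{theorem}\label{thm:scaling}
Let $\cX\dashrightarrow\cY$ be a scaling map. There are formal Laurent series $G(u)$ and $F(u)$, whose coefficients are correspondences from $I\cY$ to $I\cX$ and from $I\cX$ to $I\cY$ respectively, with
\[
F(u)\circ G(u)=\mathrm{id}_{I\cY}.
\]
In particular $\K_i(\cY)(\!(u)\!)$ is a direct summand of $\K_i(\cX)(\!(u)\!)$ for every $i$.
\end{theorem}

\begin{corollary}\label{cor:motive}
For a scaling map, $\mathfrak h(I\cY)$ is a direct summand of a finite sum of Tate twists of $\mathfrak h(I\cX)$. Hence, if $\mathfrak h(I\cX)$ is of Tate type, of abelian type, or finite-dimensional in the sense of Kimura, the same holds for $\mathfrak h(I\cY)$.
\end{corollary}

\begin{proof}
The constant term of $F(u)\circ G(u)$ is a finite sum $\sum_jF_j\circ G_{-j}=\mathrm{id}$. Split each $F_j$ and $G_{-j}$ into homogeneous components, and keep the compositions of degree zero.
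\end{proof}

\begin{corollary}
Let $Y$ be a smooth projective variety with $K_Y$ ample. Then Theorem~\ref{thm:scaling} and Corollary~\ref{cor:motive} apply to $Y$ and to every orbifold $\cX$ birational to $Y$.
\end{corollary}

\begin{proof}
Choose any ample $H_\cX$. Let $B$ be the divisor on $Y$ with $v(B)=v(H_\cX)$ for $v\in\cV(Y)\cap\cV(\cX)$, and $v(B)=v(H_\cX)+1$ for the finitely many other $v\in\cV(Y)$. Put $H_Y=B+\tau K_Y$.

Let $v=m\ord_E$ be one of the finitely many elements of $\cV(\cX)\smallsetminus\cV(Y)$, and let $a\geq0$ be the discrepancy of $E$ over $Y$. Then $v(K_\cX)-v(K_Y)=ma+m-1>0$. So for large $\tau$ the divisor $H_Y$ is ample and \eqref{eq:scaling} holds.
\end{proof}

The two theorems are proved in Section~\ref{sec:homology}.

\section{The cycle complex of the loop space}\label{sec:loops}

Fix a smooth affine variety $U$ with an \'etale map $x=(x_1,\dots,x_d)\colon U\to\mathbb A^d$. Write $\cO(U)=k[x,z]/(g)$, with as many equations $g$ as variables $z$, and with $\det(\partial g/\partial z)$ invertible on $U$.

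For a monic polynomial $p\in R[t]$, put $R[\![p]\!]=\varprojlim R[t]/p^N$ and $R(\!(p)\!)=R[\![p]\!][1/p]$. Each element has a unique expansion in powers of $p$ whose coefficients are polynomials of degree less than $\deg p$. Given an affine scheme $B$ of finite type and a monic $p\in\cO(B)[t]$, we denote by $L_p$ the functor $R\mapsto U(R(\!(p)\!))$ on $\cO(B)$-algebras. It is the union of the closed affine subschemes $L_p^M$ on which $x$ and $z$ have entries in $p^{-M}R[\![p]\!]$. For $B=\spec k$ and $p=t$ we get the \emph{loop space} $L$.

\begin{observation}
For $N$ large with respect to $M$, the translations of $x$ by the group $\Gamma_N\colon R\mapsto(p^NR[\![p]\!])^d$ lift to an action on $L_p^M$, and $L_p^M\simeq L_p^{M,N}\times_B\Gamma_N$ with $L^{M,N}_p$ of finite type.
\end{observation}

\begin{proof}
Newton's method gives a constant $c=c(M)$ with the following property. If $x,z$ have entries in $p^{-M}R[\![p]\!]$ and $g(x,z)\equiv0\bmod p^N$, with $N\geq3c$, then there is a unique $z'\equiv z\bmod p^{2c}$ with $g(x,z')=0$; moreover $z'\equiv z\bmod p^{N-c}$. This defines the action.

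A slice $L_p^{M,N}$ is given by requiring that the expansion of $x$ have no terms in $p^j$ for $j\geq N$. Truncating $z$ at a high order maps the slice to an affine scheme of finite type parametrizing approximate solutions. Newton's method provides a left inverse, so the slice is of finite type.
\end{proof}

Let $\xi$ be a point of $L_p\times S$, and let $\xi_N$ be its image in $L_p^{M,N}\times S$. Since $L_p^{M,N+1}\to L_p^{M,N}$ is an affine bundle of rank $d\deg p$, the sequence $\trdeg_kk(\xi_N)-dN\deg p$ is non-increasing.

\begin{definition}
The limit of this sequence is the \emph{dimension} $\dim\xi\in\ZZ\cup\{-\infty\}$. The point $\xi$ is \emph{fat} if its dimension is finite, that is, if it is the generic point of the fiber over $\xi_N$ for large $N$.
\end{definition}

Take the colimit of the complexes $C(L_p^{M,N}\times S)$, along flat pullbacks in $N$ and closed embeddings in $M$. We obtain a complex
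\[
C(L_p\times S)=\bigoplus_{\xi\text{ fat}}\K^M_*(k(\xi)).
\]
Its differential $\partial$ has a component from $\xi$ to $\xi'$ only when $\xi'$ is a specialization of $\xi$ of dimension $\dim\xi-1$. The local ring of $\overline{\{\xi\}}$ at $\xi'$ then comes from a finite level by adjoining indeterminates to the residue field. So it is noetherian of dimension one, with finite normalization. The component is given by the usual formula: it is the sum, over the valuations $w$ of $k(\xi)$ centered at $\xi'$, of the residue at $w$ followed by the norm to $k(\xi')$.

The following facts are read off at finite level.

\begin{enumeratea}
\item If each of $p$, $p'$ divides a power of the other, then $L_p=L_{p'}$. If $p'$ and $p''$ are comaximal, then $L_{p'p''}=L_{p'}\times_BL_{p''}$. These identifications preserve dimensions and complexes, because the systems of groups $\Gamma_N$ are cofinal in one another.
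\item The dimension of a point of a product is at most the sum of the dimensions of its projections $\xi$, $\eta$. For fat $\xi$ and $\eta$, equality holds only for the generic point $\xi\times\eta$ of $\overline{\{\xi\}}\times\overline{\{\eta\}}$.
\item If $\eta$ specializes to a fat point $\xi\neq\eta$, then $\dim\eta>\dim\xi$.
\end{enumeratea}

Now fix fat points $b_1,\dots,b_s$ of $L$, and put $\kappa_i=-1-\dim b_i$. We deform $\partial$ by letting copies of the $b_i$ collide with the origin of the $t$-line.

For $n\in\NN^s$, let $B_n$ be the affine space of $s$-tuples of monic polynomials $q_i\in k[t]$ of degrees $n_i$. Over it we have
\[
L_n=L_{tq_1\cdots q_s},\qquad L'_n=L_{q_1\cdots q_s}.
\]
The fiber of $L_n$ over the \emph{origin} $(t^{n_1},\dots,t^{n_s})$ of $B_n$ is $L$. Where all $q_i(0)\neq0$, the space $L_n$ coincides with $L\times L'_n$.

Where $q_1\cdots q_s$ has simple roots, a geometric point of $L'_n$ consists of these roots and of a loop around each of them. Let $b^n\in L'_n$ be the point at which the roots are generic, the loop around each root of $q_i$ is $b_i$, and all these data are independent. It is fat, of dimension $-\kappa\cdot n$.

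\begin{definition}
For $a\in C(L\times S)$, we denote by $D_na\in C(L\times S)$ the part of $\partial(a\times b^n)\in C(L_n\times S)$ that lies over the origin of $B_n$. We put $D=\sum_nQ^nD_n$, where $Q=(Q_1,\dots,Q_s)$ are indeterminates.
\end{definition}

Thus $D_0=\partial$. The operator $D_n$ lowers the Milnor degree by $1$ and the dimension by $1+\kappa\cdot n$.

For example, let $U=\gm$. Let $\xi_m$ be the generic loop of order $m$, with leading coefficient $c_m$, and take $b_1=\xi_1$, $b_2=\xi_{-1}$. Then $D\{c_m\}=Q_1[\xi_{m+1}]-Q_2[\xi_{m-1}]$, which is the relation defining the quantum cohomology of $\mathbb P^1$.

\begin{proposition}\label{prop:square}
We have $D^2=0$.
\end{proposition}

\begin{proof}
For $n=n'+n''$, let $j_{n'}\colon L_{n''}\to L_n$ be the closed embedding lying over $q_i\mapsto t^{n'_i}q_i$. We claim that
\begin{equation}\label{eq:boundary}
\partial(a\times b^n)=\sum_{n'+n''=n}j_{n'*}\bigl(D_{n'}a\times b^{n''}\bigr).
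\end{equation}
We check this over the stratum of $B_n$ on which each $q_i$ vanishes at $0$ to order exactly $n'_i$.

The multiplication map $B_{n'}\times B_{n''}\to B_n$ is \'etale on the open set where $t\prod q'_i$ and $\prod q''_i$ are coprime. It sends the part of this open set where $q'$ is the origin isomorphically onto the stratum. By (a), the pullback of $L_n$ is open in $L_{n'}\times L'_{n''}$, and the pullback of $a\times b^n$ is $(a\times b^{n'})\times b^{n''}$. Since $b^{n''}$ has Milnor degree zero, the boundary of this chain is $\partial(a\times b^{n'})\times b^{n''}$. Its part over the origin of $B_{n'}$ is $D_{n'}a\times b^{n''}$, which proves \eqref{eq:boundary}.

Now apply $\partial$ to \eqref{eq:boundary} and take the part over the origin. We get $\sum D_{n''}D_{n'}a=0$.
\end{proof}

\begin{observation}\label{obs:operations}
Each $D_n$ commutes, up to the usual signs, with flat pullback and proper pushforward in $S$, and with multiplication by a unit on $S$. The operator $D$ satisfies the Leibniz rule for cross products with elements of $C(S')$.
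\end{observation}

Indeed, the corresponding statements hold for $\partial$ on $L_n\times S$, by \cite[\S4, \S14]{Ro} at finite level. All these operations commute with $a\mapsto a\times b^n$, and none of them changes the image of a point in $L_n$.

\section{The comparison with twisted arcs}\label{sec:arcs}

Suppose now that $U$ is a dense open substack of an orbifold $\cX$. As $U$ is affine, its complement is a reduced divisor $\Delta$. Let $K$ be the divisor of $dx_1\wedge\dots\wedge dx_d$ on $\cX$; it is supported on $\Delta$.

Put $\cD_{r,R}=[\spec R[\![t^{1/r}]\!]/\mmu_r]$. A \emph{twisted arc} over $R$ is a representable morphism $\cD_{r,R}\to\cX$, for some $r\geq 1$. Working modulo $t^N$ one gets smooth Deligne--Mumford stacks $J_N\cX$ of dimension $dN$, which form a tower of affine bundles over $I\cX$ (see \cite{Ya}). Let $J\cX$ be their limit. For a point $\xi$ of $J\cX\times S$ we put
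\[
\dim_\cX\xi=\lim_N\bigl(\trdeg_kk(\xi_N)-dN\bigr)\leq\dim S,
\]
and we call $\xi$ fat if this is finite.

By \cite[Theorem 3.1]{BV}, a loop over a field extends to a twisted arc over the same field, for a unique $r$ and uniquely up to a unique isomorphism. So the points of $L\times S$ correspond, with the same residue fields, to the points of $J\cX\times S$ that are not arcs contained in $\Delta$. Such points have no automorphisms, so $J_N\cX$ is a scheme near their images for large $N$.

For a divisor $B$ supported on $\Delta$, let $\ord_\xi B\in\QQ$ be its order along the twisted arc, normalized by $\ord t=1$.

Over a finite extension $\Omega$ of $k(\xi)$, the arc is a $\mmu_r$-equivariant map $\gamma$ from $\spec\Omega[\![t^{1/r}]\!]$ to an \'etale chart. Choose \'etale coordinates $y_j$ on the chart that are eigenfunctions for $\mmu_r$. Then $y_j(\gamma)\in t^{a_j}\Omega[\![t]\!]$, where $a_j\in[0,1)$ is determined by the character of $y_j$. The number $\age\xi=\sum a_j$ depends only on the component of $I\cX$, and so does the class of $\ord_\xi B$ modulo $\ZZ$ when $B$ has integer coefficients.

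The first part of the next statement is a form of the change of variables formula of \cite{DL,Ya}.

\begin{proposition}\label{prop:dimension}
\mbox{}
\begin{enumerate1}
\item For every point $\xi$ of $L\times S$ we have $\dim\xi=\dim_\cX\xi-\ord_\xi K-\age\xi$.
\item If $\mu$ bounds the multiplicities of $\Delta$, then every fat point of $J\cX\times S$ satisfies
\[
\ord_\xi\Delta\leq\mu\,(\dim S-\dim_\cX\xi+1).
\]
\end{enumerate1}
In particular $L\times S$ and $J\cX\times S$ have the same fat points.
\end{proposition}

\begin{proof}
Let $\Omega_0\subseteq\Omega$ be the residue field of the image of $\xi$ in $S$. Applying a derivation of $\Omega$ over $\Omega_0$ to the coefficients of $\gamma$ gives an element of
\[
\Lambda=\bigoplus_jt^{a_j}\Omega[\![t]\!]\,\partial/\partial y_j.
\]
Let $W\subseteq\Lambda$ be the $t$-adic closure of the $\Omega$-subspace so obtained. In characteristic zero, transcendence degrees are computed by derivations, and the tangent space to $J_N\cX$ is $\Lambda/t^N\Lambda$. Hence
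\[
\dim_\cX\xi=\trdeg_k\Omega_0-c,\qquad c=\dim_\Omega\Lambda/W.
\]

For (1), consider also the lattice $\Lambda_0=\bigoplus\Omega[\![t]\!]\,\partial/\partial x_j$ in $\Lambda[1/t]$. A derivation over $\Omega_0$ kills the image of $\xi$ in $L^{M,N}\times S$ exactly when its vector lies in $t^N\Lambda_0$. So $\dim\xi-\trdeg_k\Omega_0$ is the relative dimension of $W$ with respect to $\Lambda_0$. The form $dx_1\wedge\dots\wedge dx_d$ has order $\ord_\xi K+\age\xi$ on a basis of $\Lambda$. The relative dimension of $\Lambda$ with respect to $\Lambda_0$ is therefore the negative of this number, and (1) follows.

For (2), let $\phi$ be a function on the chart with $\ord\phi(\gamma)\geq m$. Then $d\phi(w)$ has order at least $m$ for all $w\in W$. For each $j$, the space $W$ contains a nonzero combination of the vectors $t^{a_j+i}\partial/\partial y_j$ with $0\leq i\leq c$. Hence $\partial\phi/\partial y_j$ has order at least $m-c-1$ along $\gamma$. Apply this repeatedly to a local equation of $\Delta$. One of its derivatives of order at most $\mu$ is a unit, so $m\leq\mu(c+1)$.
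\end{proof}

As in Section~\ref{sec:loops}, the fat points give a complex $C(J\cX\times S)$. It has the same underlying group as $C(L\times S)$, but another differential $\partial_\cX$.

From now on we assume that the components of $\Delta$ are $\Delta_i$, for $i$ in a subset $\Sigma\subseteq\{1,\dots,s\}$, and that for $i\in\Sigma$ the point $b_i$ is the generic untwisted arc centered on $\Delta_i$. These are exactly the untwisted arcs centered on $\Delta$ with $\dim_\cX=-1$; all the others have smaller dimension. By Proposition~\ref{prop:dimension},
\[
\kappa_i=\ord_{b_i}K\qquad\text{for }i\in\Sigma.
\]
Define $m(\xi)\in\QQ^s$ by $m_i(\xi)=\ord_\xi\Delta_i$ for $i\in\Sigma$, and $m_i(\xi)=0$ otherwise. Given fat points $\xi,\xi'$ of $L\times S$, a vector $n\in\NN^s$ and a divisor $B$ supported on $\Delta$, put
\[
E(B)=\ord_\xi B+\sum_in_i\ord_{b_i}B-\ord_{\xi'}B.
\]
One can think of $E(B)$ as the degree of $B$ on the rational curves that split off during the collision.

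\begin{proposition}\label{prop:energy}
\mbox{}
\begin{enumerate1}
\item If $D_n$ has a nonzero component from $\xi$ to $\xi'$ and $B$ is semiample, then $E(B)\geq0$.
\item Suppose that $n$ is supported on $\Sigma$, and that $E(B)=0$ for an ample $B$. Then the component of $D_n$ from $\xi$ to $\xi'$ equals that of $\partial_\cX$ if $n=m(\xi')-m(\xi)$, and is zero otherwise.
\item If $\partial_\cX$ has a nonzero component from $\xi$ to $\xi'$, then $m(\xi')-m(\xi)\in\NN^s$.
\end{enumerate1}
\end{proposition}

\begin{proof}
We compare the valuations that compute the two differentials.

\step{Step 1: positivity}
Let $w'$ be a valuation of $k(\xi\times b^n)$ occurring in the component of $D_n$ from $\xi$ to $\xi'$, and let $R'$ be its completed valuation ring. The polynomial $p=t\prod q_i$ reduces to a power of $t$, so $R'[\![p]\!]=R'[\![t]\!]$. We have a point $\gamma\in U(R'[\![t]\!][1/p])$.

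Choose $l>0$ such that $lB$ is Cartier and free on $X$. A section $\phi$ of $lB$ is a regular function on $U$. Consider
\[
\widetilde\phi=\phi(\gamma)\cdot t^{\,l\ord_\xi B}\prod_iq_i^{\,l\ord_{b_i}B}.
\]
Over the fraction field of $R'$ it has no pole at any root of $p$. Since $R'(\!(p)\!)/R'[\![p]\!]$ is torsion-free over $R'$, we get $\widetilde\phi\in R'[\![t]\!]$.

Choose $\phi$ not vanishing at the center of $\xi'$. The reduction of $\widetilde\phi$ then has order $lE(B)$ in $t$, which proves (1). If $lB$ is very ample and $E(B)=0$, this $\widetilde\phi$ is a unit, so $\gamma$ extends to a morphism $\spec R'[\![t]\!]\to X$.

\step{Step 2: lifting to the stack}
Assume the hypotheses of (2). Extend $R'$ to a complete discrete valuation ring $R''$ that has algebraically closed residue field and contains the roots of $p$. Over the strict henselization of $X$ at the image of the closed point, write $\cX=[V/\Gamma]$ with $\Gamma$ finite.

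The pullback of $V$ is a $\Gamma$-torsor over $R''[\![t]\!][1/p]$. It is unramified at the roots of the $q_i$, because the loops there extend to untwisted arcs. So it extends over the Dedekind ring $R''[\![t]\!][1/t]$. By Abhyankar's lemma it is induced from the cover defined by $t^{1/r}$, through an embedding $\mmu_r\to\Gamma$. Since $V$ is finite over its quotient and $R''[\![t^{1/r}]\!]$ is normal, we get a twisted arc $\cD_{r,R''}\to\cX$ extending $\gamma$.

Its generic and special fibers are $\xi$ and $\xi'$. The pullback of $\Delta_i$ is supported on $p=0$, so its equation is $t^{m_i(\xi)}q_i$. Hence $n=m(\xi')-m(\xi)$. The two points have the same age, so Proposition~\ref{prop:dimension} gives $\dim_\cX\xi'=\dim_\cX\xi-1$. Thus the restriction $w$ of $w'$ to $k(\xi)$ is one of the valuations that compute the component of $\partial_\cX$.

\step{Step 3: the inverse construction}
Conversely, suppose that $\dim_\cX\xi'=\dim_\cX\xi-1$, and let $w$ be a valuation of $k(\xi)$ centered at $\xi'$ in $J\cX\times S$. Its completed valuation ring $R$ carries a twisted arc. By Weierstrass preparation, the pullback of $\Delta_i$ has equation $t^{m_i(\xi)}q_i$, for a unique distinguished polynomial $q_i\in R[t]$. We have $q_i(0)\neq0$, and the degree of $q_i$ is $n_i=m_i(\xi')-m_i(\xi)$. This proves (3).

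Put $q_i=1$ for $i\notin\Sigma$. Inverting $t\prod q_i$ gives an $R$-point of $L_n\times S$ whose special point is $\xi'$, over the origin. We claim that its generic point $\eta$ is $\xi\times b^n$.

The projection of $\eta$ to $L\times S$ is $\xi$. Its projection to $L_n'$ consists of the distinct roots of $\prod q_i$ and of loops $\eta_j$ around them. These are untwisted arcs centered on $\Delta$, with $\sum m(\eta_j)=n$. By (a), (b), (c) and Proposition~\ref{prop:dimension},
\begin{align*}
\dim\xi-\kappa\cdot n=\dim\xi'+1\leq\dim\eta
&\leq\dim\xi+\sum_j(1+\dim\eta_j)\\
&=\dim\xi-\kappa\cdot n+\sum_j(1+\dim_\cX\eta_j).
\end{align*}
Each $\dim_\cX\eta_j$ is at most $-1$, so equality holds throughout. Hence each $\eta_j$ is one of the $b_i$, the roots are simple and generic, and all the data are independent. This is the claim. So $R$ induces a valuation $w'$ of $k(\xi\times b^n)$ as in Step~1.

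\step{Step 4: conclusion}
The valuation $w'$ of Step~3 restricts to $w$. Conversely, start from $w'$ and restrict it as in Step~2. By uniqueness in Weierstrass preparation, the $R'$-point of $L_n\times S$ is the base change of the $R$-point of Step~3. Then the fraction field of $R$ contains $k(\xi\times b^n)$, so $R=R'$.

The two constructions are therefore inverse bijections, and they preserve completed valuation rings. So they preserve residues and norms, which proves (2).
\end{proof}

\section{The homology of the completed complex}\label{sec:homology}

We keep the notation of Section~\ref{sec:arcs}. Fix an ample divisor $H$ supported on $\Delta$, and a vector $h\in\QQ^s$ such that
\begin{equation}\label{eq:weights}
h_i\geq\ord_{b_i}H,\quad\text{with equality exactly when }i\in\Sigma.
\end{equation}

\begin{definition}
A \emph{monomial} is an expression $aQ^n$, with $n\in\ZZ^s$ and with $a\in\K^M_j(k(\xi))$ for a fat point $\xi$ of $L\times S$. Its \emph{degree} is $\dim\xi+\kappa\cdot n$, and its \emph{action} is $h\cdot n-\ord_\xi H$.

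The group $\hC(S)$ consists of the formal sums of monomials that involve finitely many degrees and Milnor degrees, and have finitely many terms of action below any given bound.
\end{definition}

The actions lie in a discrete subgroup of $\QQ$. The operator $D$ lowers the degree by one. Its component $Q^nD_n$ from $\xi$ to $\xi'$ raises the action by
\begin{equation}\label{eq:increase}
E(H)+\sum_in_i(h_i-\ord_{b_i}H),
\end{equation}
and all terms of this sum are non-negative.

\begin{observation}
The operator $D$ acts on $\hC(S)$.
\end{observation}

\begin{proof}
Fix $\xi$ and a bound on \eqref{eq:increase}; we must bound $n$. The $n_i$ with $i\notin\Sigma$ are bounded, and so is $E(H)$. Then $E(B)$ is bounded for every $B$, because $cH\pm B$ is ample for large $c$.

We have $\dim\xi'=\dim\xi-1-\kappa\cdot n$, and $\kappa_i=\ord_{b_i}K$ for $i\in\Sigma$. So the bound on $E(K)$ bounds $\dim\xi'+\ord_{\xi'}K$. By Proposition~\ref{prop:dimension} this bounds $\dim_\cX\xi'$, and then $\ord_{\xi'}\Delta$. The bound on $E(\Delta)$ now bounds the $n_i$ with $i\in\Sigma$.
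\end{proof}

Let $\cH(S)$ be the homology of $(\hC(S),D)$ in Milnor degree zero, filtered by the action. For $S$ smooth and projective, let $\cN(S)$ be the group of series
\[
\sum_{n\in\ZZ^s}\alpha_nQ^n,\qquad\alpha_n\in\CH_*(T\times S),\quad\alpha_n\circ\pi=\alpha_n,
\]
such that $\kappa\cdot n$ takes finitely many values on the nonzero terms, and finitely many nonzero terms have $h\cdot n$ below any given bound.

\begin{proposition}\label{prop:homology}
For smooth projective $S$ and $S'$, each $\beta\in\CH_*(S\times S')$ induces a map $\beta_*\colon\cH(S)\to\cH(S')$ preserving the filtration. There is an isomorphism
\[
\Theta\colon\cN(S)\longrightarrow\cH(S),
\]
linear in the $Q_i^{\pm1}$ and bicontinuous in each degree, such that $\beta_*\Theta(\alpha)=\Theta(\beta\circ\alpha)$.
\end{proposition}

\begin{proof}
Let $\cF^c\subseteq\hC(S)$ be the subcomplex of elements of action at least $c$, and let $\gr^c$ be the graded pieces.

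\step{Step 1: the associated graded complex}
Send an element $a$ of $C(J\cX\times S)$ supported at $\xi$ to $aQ^{\lfloor m(\xi)\rfloor}$. The action of this monomial is $h\cdot(\lfloor m(\xi)\rfloor-m(\xi))$, which depends only on the component of $I\cX$. Its degree differs from $\dim_\cX\xi$ by a constant that also depends only on the component. By \eqref{eq:weights} and Proposition~\ref{prop:energy}, we get an isomorphism of complexes
\begin{equation}\label{eq:gr}
\bigoplus_{n\in\ZZ^s}Q^n\,\bigl(C(J\cX\times S),\partial_\cX\bigr)\simeq\bigoplus_c\gr^c.
\end{equation}

The scheme $J_T=J\cX\times_{I\cX}T$ is the limit of a tower of affine bundles over $T$. So the pullback $C(T\times S)\to C(J_T\times S)$ is a quasi-isomorphism \cite[Proposition 8.6]{Ro}. Composing it with $e^{-1}$ times the pushforward along the finite flat map $\nu\colon J_T\to J\cX$ gives
\[
\lambda\colon C(T\times S)\longrightarrow C(J\cX\times S).
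\]
We have $\nu_*\nu^*=e$, and by flat base change $\nu^*\nu_*$ is induced by $T\times_{I\cX}T$. Hence $\lambda$ is surjective on homology in every Milnor degree. In Milnor degree zero it identifies the homology of the target with $\{\alpha\in\CH_*(T\times S):\alpha\circ\pi=\alpha\}$.

\step{Step 2: the action of correspondences}
The operations of Observation~\ref{obs:operations} act on each $\cF^c$, and induce the usual operations on the left side of \eqref{eq:gr}. A closed subscheme of $S$ and its complement give a short exact sequence of the complexes $\cF^c$, hence a boundary map. Pullback along a vector bundle over $S$ is a quasi-isomorphism on each $\gr^c$, being a retract of the same pullback for $J_T$. By completeness it is a quasi-isomorphism on each $\cF^c$.

These are the ingredients of Rost's pullback along a regular embedding \cite[\S\S11--12]{Ro}. We need it for the diagonal $\delta$ of a smooth scheme $V$. The deformation to the normal cone of $\delta$ contains the tangent bundle $TV$ as a closed subscheme, with complement $V\times V\times\gm$. Given a class with parameters in $V\times V\times S'$, pull it back to $V\times V\times\gm\times S'$, multiply by the coordinate of $\gm$, and take the boundary on $TV\times S'$. Then invert the pullback from $V\times S'$. This defines $\delta^*$.

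For $V$ projective and $\beta\in A(V\times S')$, of any Milnor degree, we put
\[
\beta_*y=\mathrm{pr}_{S'*}\,\delta^*(y\times\beta).
\]
This is defined, compatibly, on the homology of $\hC$, of $\cF^c$ and of $\gr^c$. On Chow groups the same formula is the composition of correspondences \cite[\S14]{Ro}.

Operations of the above kinds, performed on different factors of a product of parameter spaces, commute on homology up to the usual signs. This is clear from the definitions and Observation~\ref{obs:operations}, except for two boundary maps, where it follows from $D^2=0$.

\step{Step 3: every class lifts}
Let $\theta\in\hC(T)$ be the element that corresponds under \eqref{eq:gr} to the cycle $\lambda([\delta(T)])\in C(J\cX\times T)$. It is a finite sum of monomials. It has Milnor degree zero, so $D\theta=0$.

For $\alpha\in A(T\times S)$ put $\Theta(\alpha)=\alpha_*\theta$. Suppose that $\alpha$ lies over one component of $I\cX$, and let $c$ be the corresponding action. Only the part of $\theta$ over that component contributes, so $\Theta(\alpha)$ is represented by a cycle in $\cF^c$. Since $\lambda$ commutes with the operations on parameters and the diagonal acts as the identity, the image of $\Theta(\alpha)$ in the homology of $\gr^c$ is $\lambda(\alpha)$.

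By Step~1 it follows that every homology class of every $\gr^c$, in every Milnor degree, lifts to a cycle of $\cF^c$.

As a consequence,
\begin{equation}\label{eq:strict}
\cF^c\cap D\hC(S)=D\cF^c.
\end{equation}
Indeed, let $y\in\cF^{c'}$ with $c'<c$ and $Dy\in\cF^c$. The leading term of $y$ is a cycle of $\gr^{c'}$. Subtracting from $y$ a lift of its class and a boundary, we raise $c'$ without changing $Dy$. After finitely many repetitions, $y\in\cF^c$.

\step{Step 4: conclusion}
Extend $\Theta$ to $\cN(S)$ by linearity in the $Q_i^{\pm1}$ and continuity. By \eqref{eq:strict}, the filtration of $\cH(S)$ is complete and separated in each degree, and its graded pieces are the homology groups of the $\gr^c$ in Milnor degree zero. By Steps~1 and~3, $\Theta$ is an isomorphism on graded pieces. So it is a bicontinuous isomorphism.

Finally, $\Theta(\alpha)$ is obtained from $\theta\times\alpha$ by operations on the factors $T$ only, while $\beta_*$ involves only $S$ and $S'$. By Step~2 the two commute, that is, $\beta_*\Theta(\alpha)=\Theta(\beta\circ\alpha)$.
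\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scaling}]
Choose a transcendence basis $x_1,\dots,x_d$ of the function field. We may compute $K_\cX$ and $K_\cY$ with $dx_1\wedge\dots\wedge dx_d$, after changing $H_\cY$ by a rational multiple of a principal divisor. Choose an affine scheme $U$, open and dense in both stacks, on which $x$ is \'etale and which misses the supports of $H_\cX$ and $H_\cY$.

Let $v_1,\dots,v_s$ be the distinct elements of $\cV(\cX)\cup\cV(\cY)$ defined by the components of $\cX\smallsetminus U$ and of $\cY\smallsetminus U$. Let $b_i\in L$ be the generic untwisted arc centered on the divisor of $v_i$. If $v_i$ belongs to both sets, the two stacks give the same point $b_i$. We have $\ord_{b_i}=v_i$. Put
\[
h_i=\begin{cases}v_i(H_\cX)&\text{if }v_i\in\cV(\cX),\\ v_i(H_\cY-\tau K_\cY)&\text{if }v_i\in\cV(\cY),\end{cases}
\qquad h'=h+\tau\kappa.
\]
Recall that $\kappa_i=v_i(K_\cX)$ in the first case and $\kappa_i=v_i(K_\cY)$ in the second. So \eqref{eq:scaling} says precisely that $h$ is well defined, and that \eqref{eq:weights} holds both for $(\cX,H_\cX,h)$ and for $(\cY,H_\cY,h')$. We obtain two completions $\hC_\cX(S)$ and $\hC_\cY(S)$ of the same group of monomials, with the same differential $D$.

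We compare the two actions. By \eqref{eq:scaling}, every section of $lH_\cY$ is a section of $l(H_\cX+\tau K_\cX)$. Since $lH_\cY$ is free for suitable $l$, every loop $\xi$ satisfies
\[
\ord_\xi H_\cY\leq\ord_\xi(H_\cX+\tau K_\cX).
\]
For a monomial $aQ^n$ of degree $j$ supported at $\xi$, the action for $\cY$ minus the action for $\cX$ is therefore
\begin{equation}\label{eq:key}
\tau\,\kappa\cdot n+\ord_\xi H_\cX-\ord_\xi H_\cY\;\geq\;\tau\,(j-\dim\xi-\ord_\xi K_\cX)\;\geq\;\tau\,(j-\dim S).
\end{equation}
The last inequality follows from Proposition~\ref{prop:dimension}(1) and from $\tau>0$.

Hence $\hC_\cX(S)\subseteq\hC_\cY(S)$, continuously in each degree. The induced map $\iota\colon\cH_\cX(S)\to\cH_\cY(S)$ commutes with correspondences, since it commutes with all the operations that define them.

The cycle $\theta_\cY$ is a finite sum, so it lies in $\hC_\cX(T_\cY)$. Hence $\Theta_\cY(\pi_\cY)=\pi_{\cY*}\theta_\cY$ is in the image of $\iota$. By Proposition~\ref{prop:homology} there are $F\in\cN_\cX(T_\cY)$ and $G\in\cN_\cY(T_\cX)$ with
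\[
\Theta_\cX(F)=\pi_{\cY*}\theta_\cY\ \text{ in }\cH_\cX(T_\cY),\qquad
\Theta_\cY(G)=\iota\,\Theta_\cX(\pi_\cX)\ \text{ in }\cH_\cY(T_\cX).
\]
When $\kappa\cdot n$ is bounded, $h$ and $h'$ impose the same convergence condition, so these series can be composed. We get
\[
\Theta_\cY(\pi_\cY)=\iota\,\Theta_\cX(F\circ\pi_\cX)=F_*\,\iota\,\Theta_\cX(\pi_\cX)=F_*\Theta_\cY(G)=\Theta_\cY(F\circ G).
\]
As $\Theta_\cY$ is injective, $F\circ G=\pi_\cY$. Replace $F$ by $\pi_\cY\circ F$ and $G$ by $\pi_\cX\circ G$. To conclude, substitute $Q^n=u^{\,l\,h\cdot n}$, where $l$ is a common denominator of the $h_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flip}]
Choose an ample divisor $A$ on $Z$ such that $H_\cX=A-K_\cX$ and $H_\cY=A+K_\cY$ are ample, and take $\tau=2$.

\step{Step 1: the map is a scaling map}
Both lines of \eqref{eq:scaling} read $v(B)\geq0$, where $B=K_\cX-K_\cY$ is an effective divisor on a common resolution $W$. Equality holds if $v$ is common to the two stacks. We must show the converse.

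Let $v\in\cV(\cX)\cup\cV(\cY)$, with corresponding prime divisor $E\subseteq W$. Suppose that $E$ is exceptional over $Z$. Through a general point of $E$ there passes a curve in $E$ that is contracted in $Z$, but not in both $X$ and $Y$. The divisor $B$ has negative degree on it. So $E$ lies in the support of $B$, and $v(B)>0$.

If $E$ is not exceptional, then $X$ and $Y$ agree at its generic point. In this case $v(B)=0$ says that the two generic stabilizers have the same order, so $v$ is common.

\step{Step 2: the series can be taken finite}
In the preceding proof, choose $U$ also missing the support of $A$. Put $a_i=v_i(A)$, so that $h=a-\kappa$. Define the \emph{weight} of a monomial with exponent $n$, supported at $\xi$, as $a\cdot n-\ord_\xi A$. It is the same for $\cX$ and for $\cY$.

Since $A$ is semiample, Proposition~\ref{prop:energy}(1) shows that $D$ does not lower weights. So the part $D^0$ of $D$ that preserves weights has square zero. It satisfies Observation~\ref{obs:operations}, since the operations on parameters preserve weights. A component of $D$ that preserves one of the two actions has $n=m(\xi')-m(\xi)$ for the corresponding stack, hence $E(A)=0$. So $D^0$ has the same associated graded complexes as $D$.

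These are the only properties of $D$ that we used. Thus Proposition~\ref{prop:homology} and the preceding proof apply to $D^0$, and now all the maps respect weights. The cycles $\theta_\cX$ and $\theta_\cY$ involve finitely many weights. Hence $a\cdot n$ takes finitely many values on the nonzero terms of $F$ and of $G$. The same holds for $\kappa\cdot n$, and therefore for $h\cdot n$. By the definition of $\cN$, the series $F$ and $G$ are finite sums.

Setting all the $Q_i$ equal to $1$ gives the required correspondences. The statement on K-theory follows from Proposition~\ref{prop:K}. For varieties we have $e=1$, and no denominator has been introduced in any cycle.
\end{proof}

\begin{remark}
For a flop, the complex of Section~\ref{sec:loops} still has two completions, which compute the Chow groups of the two sides. But no choice of $\tau$ relates the two ample classes, so there is no inequality \eqref{eq:key} to compare the completions. The invariance of rational K-theory under arbitrary flops does not follow from our argument.
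\end{remark}

\end{document}
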